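\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{open}[theorem]{Problem}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{The scaling limit of the giant tree of a uniform random forest\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

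\begin{abstract}
The arboreal gas gives each forest of a graph probability proportional to $\beta^{\#\text{edges}}$; at $\beta=1$ it is the uniform measure on forests. We prove that on the torus $\ZZ_L^d$ its largest tree, with distances divided by a constant multiple of $L^{d/2}$, converges to the Brownian continuum random tree in the Gromov--Prohorov topology. This holds for all large $\beta$ when $d\ge100$, and for all $\beta\ge1$ when $d$ is large enough. The proof is probabilistic and uses no correlation inequality for the gas.
\end{abstract}

\section{Introduction}

Pick an acyclic set $F$ of edges of the torus $\ZZ_L^d$ with probability proportional to $\beta^{|F|}$. This is the \textbf{arboreal gas}, and the uniform spanning tree (UST) is its limit as $\beta\to\infty$. We prove that in high dimensions, at fixed $\beta$, the largest tree of $F$ rescales to Aldous' Brownian continuum random tree (CRT) \cite{A1,A3}.

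For the UST of the torus, convergence to the CRT of the distances between random vertices was proved by Peres and Revelle \cite{PR} for $d\ge5$ and by Schweinsberg \cite{S} for $d=4$. Archer, Nachmias and Shalev \cite{ANS} strengthened the former result to Gromov--Hausdorff--Prohorov (GHP) convergence. These works rest on Wilson's algorithm and negative association. Neither tool is available when $\beta<\infty$. Throughout, $n=L^d$.

\begin{theorem}\label{thm:main}
There is an absolute constant $A$ with the following property. Let $d\ge100$ and $\beta\ge1$ satisfy $\beta d\ge A$. Let $\T_L$ be a largest tree of the arboreal gas on $\ZZ_L^d$, with its graph distance $d_{\T_L}$ and uniform probability measure $\mu_L$. There exist $\theta,\sigma\in(0,\infty)$, depending only on $d$ and $\beta$, such that as $L\to\infty$ the largest and second largest trees have $(\theta+o(1))n$ and $o(n)$ vertices in probability, and
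\[
\Big(\T_L,\frac{d_{\T_L}}{\sigma\sqrt n},\mu_L\Big)\overset{(d)}{\longrightarrow}(\T,d_\T,\mu)
\]
in the Gromov--Prohorov topology, where $(\T,d_\T,\mu)$ is the CRT.
\end{theorem}

\begin{remark}
The theorem applies to a uniformly random forest as soon as $d\ge\max(A,100)$. It falls short of what is known for the UST in two respects: we need $d\ge100$ instead of $d\ge5$, and we do not obtain GHP convergence. See Section \ref{sec:end}.
\end{remark}

On the complete graph the sizes of the trees are well understood \cite{LuP,MY}, and the giant is a uniform labelled tree, to which Aldous' theorem applies directly. On $\ZZ^2$ there is no infinite tree for any $\beta$ \cite{BCHS}. For $d\ge3$ and large $\beta$, Bauerschmidt, Crawford and Helmuth \cite{BCH} proved the existence of a macroscopic tree by a renormalisation group analysis, and asked whether scaling limits can be constructed \cite[Section 1.4]{BCH}. To our knowledge, Theorem \ref{thm:main} is the first answer in high dimensions.

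Given its vertex set $S$, the giant is a UST of the subgraph induced by $S$. Halberstam and Hutchcroft \cite{HH} developed this observation in infinite volume and explained the obstacle to using it in high dimensions. The other trees behave like critical clusters at every large $\beta$, so $S$ has slowly decaying correlations, and a high density of $S$ alone says nothing about random walk on it. Most of our work goes into showing that $S$ is well connected. We remove the other trees in order of size. At each scale, an entropy comparison with the UST shows that the next group of trees is sparse, and a Poincar\'e inequality shows that it is evenly spread. We do not use the results of \cite{BCH}.

\subsection{Standard notation and definitions}

Isolated vertices count as trees of $F$. An edge of the underlying graph is \textbf{separating} if its endpoints lie in different trees. Deleting an edge $e\in F$ splits its tree into two \textbf{sides}, and $e$ is \textbf{$m$-central} if both have at least $m$ vertices. We identify a vertex set with the subgraph it induces. For $0<h\le1$, a set $\K$ is an \textbf{$h$-expander} if every $A\subset\K$ sends at least $h\min(|A|,|\K\setminus A|)$ edges to $\K\setminus A$.

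On a graph with degrees at most $2d$, \textbf{random walk} crosses each incident edge with probability $1/4d$ and otherwise stays put. Its transition matrix is symmetric, so the uniform measure is stationary.

The CRT is coded by twice a standard Brownian excursion, so that it is the limit of the UST of the complete graph $K_M$ with distances divided by $\sqrt M$. Convergence in distribution in the Gromov--Prohorov topology is equivalent to convergence in law, for each $k$, of the matrix of distances between $k$ independent samples from the measure \cite{GPW}, \cite[Corollary 2.8]{Lo}.

\subsection{The general theorem}

The graph induced by $S$ is not transitive, and we control random walk on it only from typical starting points. We therefore need a version of the Peres--Revelle theorem that tolerates traps. For a finite graph $H$ with $N$ vertices, let $X,Y$ be independent random walks from the same uniform vertex, and put
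\[
\psi_{s,t}(H)=\pr\big(X_a=Y_b\text{ for some $a,b$ with }s\le\max(a,b)\le t\big),\qquad \psi_s(H)=\psi_{s,N^{1/4}}(H).
\]

\begin{assumption}\label{assn}
The graphs $H$ form a sequence of connected graphs with degrees at most $2d$ and $N\to\infty$ vertices, such that:
\begin{enumerate}
\item seen from a uniform vertex, $H$ converges locally in law to a random rooted graph $(I,o)$;
\item $H$ contains an $N^{-1/40}$-expander with $(1-o(1))N$ vertices;
\item $\lim_{s\to\infty}\limsup_{N\to\infty}\psi_s(H)=0$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:general}
Under Assumption \ref{assn} there is $\sigma_0\in(0,\infty)$, determined by the law of $(I,o)$, such that the UST of $H$, with its uniform measure and with distances divided by $\sigma_0\sqrt N$, converges in distribution to the CRT in the Gromov--Prohorov topology.
\end{theorem}

\subsection{Corollaries}

The subtree of the CRT spanned by $k$ samples has squared length with the $\chi^2$ law with $2k-2$ degrees of freedom \cite{A3}. This length is a continuous function of the distances, so Theorem \ref{thm:main} gives the following.

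\begin{corollary}
In the setting of Theorem \ref{thm:main}, the probability that $k\ge2$ independent uniform vertices are joined by a subtree of $F$ with at most $t\sigma\sqrt n$ edges tends to $\theta^k\,\pr(\chi^2_{2k-2}\le t^2)$. In particular, the intrinsic ball of radius $t\sigma\sqrt n$ about the origin has expected volume $(\theta^2(1-e^{-t^2/2})+o(1))n$.
\end{corollary}

\subsection{Organization}

Section \ref{sec:prelim} collects the tools. Section \ref{sec:core} contains the multiscale argument, assuming one estimate which is proved in Section \ref{sec:thin}. In Section \ref{sec:walk} we verify Assumption \ref{assn} for the giant and deduce Theorem \ref{thm:main}. Section \ref{sec:crit} proves Theorem \ref{thm:general}, and Section \ref{sec:end} lists open problems.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants that may change from line to line. We ignore integer parts.

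\subsection{Loop-erased random walk and Wilson's algorithm}

The \textbf{retained times} of a finite path $X$ are $\lambda_0=0$ and $\lambda_{i+1}=1+\max\{t:X_t=X_{\lambda_i}\}$, for as long as these are defined. The loop-erasure is $\LE(X)=(X_{\lambda_i})$. A time $t$ is a \textbf{cut time} if the path up to time $t$ is disjoint from the path after time $t$. In that case the two parts can be loop-erased separately.

Wilson's algorithm \cite{W} samples a UST by starting from a root and going through the vertices in any order, each time adding the loop-erasure of a random walk stopped on hitting the current tree. We call the added paths \textbf{branches}. If a new vertex, the \textbf{sun}, is joined to a connected graph $H$ by edges of arbitrary weights, then the weighted UST of the new graph, restricted to $H$, is stochastically dominated by the UST of $H$ \cite[Lemma 10.3]{LP}.

The \textbf{trace} of the walk on a set $E$ is the sequence of its visits to $E$. Its transition matrix $Q$ is symmetric with diagonal at least $1/2$, and hence positive semidefinite. Moreover,
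\begin{equation}\label{eq:trace}
\langle f,(1-Q)f\rangle=\frac1{4d}\sum_{uv}\big(\tilde f(u)-\tilde f(v)\big)^2,
\end{equation}
where the sum is over edges and $\tilde f$ is the harmonic extension of $f$. The same is true for a walk killed on a set disjoint from $E$, with $\tilde f=0$ on that set. Finally, by Kac's formula, a walk on a connected graph started uniformly in $E$ spends on average $M/|E|$ steps at each vertex of the graph before its $M$th return to $E$.

\subsection{Resampling}

Let $\F_m$ be the $\sigma$-field generated by the trees with fewer than $m$ vertices, and let $U_m$ be the set of vertices of the remaining trees. Given $\F_m$, the restriction of $F$ to $U_m$ has law proportional to $\beta^{|F|}$ on those forests of $U_m$ whose trees all have at least $m$ vertices. For an edge $e$ with both endpoints in $U_m$, the map $F\mapsto F+e$ therefore gives
\begin{equation}\label{eq:switch}
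\pr(e\text{ is separating}\mid\F_m)=\beta^{-1}\,\pr(e\text{ is $m$-central}\mid\F_m).
\end{equation}
The torus has $dn$ edges, which are all equivalent, and $|F|\le n$. Taking $m=1$, we get
\begin{equation}\label{eq:crude}
\pr(e\text{ is separating})\le(\beta d)^{-1}.
\end{equation}

\subsection{Concentration and the local limit}

The next inequality reflects the log-concavity of the forest polynomial \cite{ALOV,BH}. Spectral gap bounds of this form are known for independent sets of any matroid; see \cite{CCCYZ,LL}. We include a proof by the Bochner method of \cite{BCDP}.

\begin{lemma}\label{lem:poincare}
For the arboreal gas on a finite graph with edge weights $\beta_e>0$, and any function $g$,
\[
\Var g\le\E\sum_{e\in F}\big(g(F)-g(F-e)\big)^2 .
\]
\end{lemma}

\begin{proof}
Consider the chain that deletes each edge at rate $1$ and adds each separating edge $e$ at rate $\beta_e$. It is irreducible and reversible. Let $\cL$ be its generator and put $\nabla_eg(F)=g(F+e)-g(F)$. Then
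\[
-\E[g\,\cL g']=\E\sum_{e\text{ separating}}\beta_e\nabla_eg\,\nabla_eg',
\]
and for $g'=g$ this is the right side of the claimed inequality. By the spectral theorem it suffices to show that $\E(\cL g)^2\ge-\E[g\cL g]$.

Write $f\parallel e$ if $f$ and $e$ join the same two trees; this includes $f=e$. Expanding the definitions gives, for separating $e$,
\[
-\nabla_e\cL g=\nabla_eg-\cL_e\nabla_eg+\sum_{f\parallel e}\beta_f\nabla_fg,
\]
where $\cL_e$ generates the chain restricted to the forests for which $e$ is separating. Multiply by $\beta_e\nabla_eg$, sum over $e$ and take expectations. The left side gives $\E(\cL g)^2$, and the first term on the right gives $-\E[g\cL g]$. The second term contributes a nonnegative amount, since the restricted chain is reversible. The third gives a sum of squares, one for each pair of adjacent trees.
\end{proof}

The following consequence is what makes $\theta$ and $\sigma$ independent of $L$.

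\begin{lemma}\label{lem:local}
As $L\to\infty$, the gas on $\ZZ_L^d$ converges weakly to a measure $\pr_\infty$ on forests of $\ZZ^d$. The spatial average of any local function converges in probability to its mean under $\pr_\infty$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a local function, fix $R<L-1$, and let $g$ be the sum of the translates of $\varphi$ that depend only on edges inside $[0,R)^d$. Multiply the weights of the edges leaving this cube by $t\in(0,1]$, and let $g'$ count how many of them are in $F$. Constants here depend on $\varphi,d,\beta$. Lemma \ref{lem:poincare} gives $\Var_tg\le CR^d$ and $\Var_tg'\le\E_tg'\le CtR^{d-1}$, so
\[
\Big|\frac{d}{dt}\E_tg\Big|=\frac{|\Cov_t(g,g')|}t\le Ct^{-1/2}R^{d-1/2}.
\]
Hence $\E\varphi$ is within $CR^{-1/2}$ of $R^{-d}\E_0g$, which does not depend on $L$. So $\E\varphi$ converges. The spatial average has variance $O(1/n)$, again by Lemma \ref{lem:poincare}.
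\end{proof}

Limits of the gas on tori are translation-invariant Gibbs measures in the sense of \cite{HH}, so we may use the following result.

\begin{theorem}[{\cite[Theorems 1.3 and 1.4]{HH}}]\label{thm:HH}
Under $\pr_\infty$, almost surely, the set $I_\infty$ of vertices in infinite trees induces a connected subgraph of $\ZZ^d$, and every infinite tree is one-ended.
\end{theorem}

\subsection{Expanders}

Let $\K$ be an $h$-expander with degrees at most $D$. By Cheeger's inequality \cite{Mo} its Laplacian has spectral gap at least $h^2/2D$. If $f$ vanishes on a fraction at least $\rho$ of $\K$, its variance is at least $\rho$ times its mean square, and so
\begin{equation}\label{eq:cheeger}
\sum_{uv\subset\K}(f(u)-f(v))^2\ge\frac{\rho h^2}{2D}\sum_{v\in\K}f(v)^2.
\end{equation}
The four lemmas below are variants of standard facts. We write $\partial A$ for the edge boundary.

\begin{lemma}[Pruning]\label{lem:prune}
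Let $W$ be a finite graph in which $|\partial A|\ge h\min(|A|,|W\setminus A|)-\Delta$ for all $A$, where $0\le\Delta<h|W|/10$. Then $W$ contains an $h/2$-expander omitting at most $2\Delta/h$ vertices.
\end{lemma}

\begin{proof}
Let $A_0$ be a largest set with $|A_0|\le|W|/2$ and $|\partial A_0|\le h|A_0|/2$. Then $|A_0|\le2\Delta/h$. Suppose that $W\setminus A_0$ splits into nonempty sets $A,B$ with $|A|\le|B|$, joined by fewer than $h|A|/2$ edges. Then $|\partial B|\le h(|A_0|+|A|)/2$, so $|B|<|W|/2$ by the maximality of $A_0$. Thus $h|B|-\Delta\le\Delta+h|B|/2$, which gives $|B|\le4\Delta/h$ and $|W|\le10\Delta/h$. This is a contradiction.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
Let $(\K_k)$ be indexed by a box of $\ZZ^p$ with at most $\ell$ points on each side. Suppose that $N_\emptyset$ of these sets are empty, that the others are $h$-expanders with at most $V$ vertices, and that no vertex lies in more than $\nu$ of them. Suppose also that nonempty sets with adjacent indices are joined by $V/4$ disjoint paths of length $0$ or $1$. Put
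\[
W=\bigcup_k\K_k,\qquad h'=\frac h{17p\nu\ell},\qquad\Delta=|Z|+hVN_\emptyset,
\]
where $Z$ is any set of edges of $W$. If $\Delta<h'|W|/10$, then the graph $W-Z$ contains an $h'/2$-expander omitting at most $2\Delta/h'$ vertices.
\end{lemma}

\begin{proof}
Let $A\subset W$. Colour $k$ black if $|A\cap\K_k|>|\K_k|/2$ and white otherwise, and let $N_0$ be the size of the smaller colour class. The numbers $a_k=\min(|\K_k\cap A|,|\K_k\setminus A|)$ have sum at most $\nu|\partial A|/h$.

By the edge-isoperimetric inequality in a box, at least $N_0/\ell-2pN_\emptyset$ adjacent pairs $k,k'$ have different colours and nonempty sets. For such a pair, $V/4$ is at most $a_k+a_{k'}$ plus the number of edges of $\partial A$ from the part of the black set inside $A$ to the white set. Summing gives $\frac V4(N_0/\ell-2pN_\emptyset)\le4p\nu|\partial A|/h$. Therefore
\[
\min(|A|,|W\setminus A|)\le VN_0+\sum_ka_k\le17p\nu\ell\,\big(|\partial A|/h+VN_\emptyset\big).
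\]
Now apply Lemma \ref{lem:prune} to $W-Z$.
\end{proof}

\begin{lemma}[Thickening]\label{lem:thick}
In a graph with degrees at most $2d$, the $k$-neighbourhood of an $h$-expander is an $h(2d+2)^{-k}$-expander.
\end{lemma}

\begin{proof}
It suffices to treat $k=1$. Let $A$ be a subset of the neighbourhood of $\K$. By symmetry assume that $|A\cap\K|\le|\K|/2$, so that $|A\cap\K|\le|\partial A|/h$. Each vertex of $A\setminus\K$ is adjacent to $A\cap\K$ or incident to $\partial A$. Hence $|A|\le(2d+2)|\partial A|/h$.
\end{proof}

\begin{lemma}[Spreading]\label{lem:spread}
In a finite connected graph with degrees at most $2d$, let $E$ be a union of $h$-expanders, each with at least $V\ge2$ vertices, such that no vertex lies in more than $\nu$ of them. The trace on $E$ satisfies $Q^M(x,y)\le5/V$ for all $x,y$ and $M\ge C(d,\nu)h^{-2}\log V$.
\end{lemma}

\begin{proof}
Let $f$ be a probability vector on $E$. The function $g=(f-2/V)_+$ vanishes on at least half of each expander, and $\|f\|_2^2\le\|g\|_2^2+4/V$. By \eqref{eq:trace} and \eqref{eq:cheeger}, $\langle f,(1-Q)f\rangle\ge ch^2(\|f\|_2^2-4/V)$. Since $Q^2\le Q$, it follows that
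\[
\|Qf\|_2^2-4/V\le(1-ch^2)\big(\|f\|_2^2-4/V\big).
\]
Iterate, and use $Q^{2M}(x,y)\le\|Q^M\delta_x\|_2\|Q^M\delta_y\|_2$ together with the fact that $\max Q^M$ is nonincreasing.
\end{proof}

\section{The expanding core}\label{sec:core}

From here until the end of Section \ref{sec:walk} we are in the setting of Theorem \ref{thm:main}. Let $R_*$ be a large power of two, chosen below as an absolute constant, and put $A=100R_*^{416}$. For large $L$, choose powers of two $R_0<\dots<R_J$ with
\[
R_*\le R_0<R_*^4,\qquad R_j^4/8\le R_{j+1}\le R_j^4,\qquad L/2<R_J\le L.
\]
This is done by starting from $R_J$ and repeatedly dividing the exponent by four, rounding up. Set
\[
h_j=R_j^{-5/4},\qquad m_j=R_j^{21},\qquad V_j=R_j^{100}.
\]
The aim of this section is the following theorem, whose constants may depend on $d$.

\begin{theorem}\label{thm:core}
There are random sets $\K^*,E_0,\dots,E_J$, all contained in one tree of $F$, such that:
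\begin{enumerate}[(I)]
\item with probability $1-o(1)$, the set $\K^*$ is a $cL^{-9/4}$-expander with at least $cn$ vertices;
\item the expected number of vertices of the torus at distance more than $100R_j$ from $\K^*$ is at most $CnR_j^{-1/4}$;
\item $E_j$ is a union of $h_j/2$-expanders, each with at least $V_j/2$ vertices, no vertex lying in more than $C$ of them, and $\E|\K^*\setminus E_j|\le CnR_j^{-3}$.
\end{enumerate}
\end{theorem}

The main input says that central edges are rare inside expanders, whatever the rest of $U_m$ looks like. Let $\Sigma_m$ be the set of endpoints of $m$-central edges.

\begin{theorem}\label{thm:thin}
There is an absolute constant $C_0$ such that the following holds. Let $3\le m\le n$ and $m^{-1/2}\le h\le1$, put $\rho=C_0\,d\,h^{-1}\sqrt{(\log m)/m}$, and let $V\ge2m/\rho$. Let $(\K_i)$ be disjoint $\F_m$-measurable subsets of $U_m$. Suppose that each is either empty, or an $h$-expander with degrees at most $200$ and at least $V/2$ vertices. Then
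\[
\E\Big|\Sigma_m\cap\bigcup_i\K_i\Big|\le5\rho n .
\]
\end{theorem}

We prove this in Section \ref{sec:thin}.

\subsection{Bootstrap argument}

All constants in this subsection are absolute. To achieve this we work in $100$-dimensional \textbf{slices}, that is, translates of $\ZZ_L^{100}\times\{0\}^{d-100}$. Consider the boxes
\[
B_j(x)=x+[0,R_j)^{100}\times\{0\}^{d-100},
\]
which have $V_j$ vertices. We define a \textbf{core} $\K_j(x)\subset B_j(x)\cap U_{m_j}$ which is either empty or an $h_j$-expander with at least $(1-\delta_j)V_j$ vertices. Here $\delta_0=0$ and $\delta_{j+1}=\delta_j+CR_j^{-1/4}$, so that $\delta_j\le1/10$ if $R_*$ is large.

Let $\K_0(x)=B_0(x)$ if this box lies in $U_{m_0}$, and let $\K_0(x)=\emptyset$ otherwise. For the inductive step, write $R=R_j$ and consider the array
\[
\K_j(x+kR/2),\qquad k\in\{0,\dots,2R_{j+1}/R-2\}^{100}\times\{0\}^{d-100}.
\]
Let $W$ be its union and $N_\emptyset$ its number of empty cores. Let $Z$ be the set of separating edges of $W$ that have an endpoint outside $U_{m_{j+1}}$, and define the \textbf{damage}
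\[
\Delta_j(x)=|Z|+h_jV_jN_\emptyset .
\]
If $\Delta_j(x)>R^{-9/2}V_{j+1}$, put $\K_{j+1}(x)=\emptyset$.

Otherwise we apply Lemma \ref{lem:glue} with $p=100$, $\nu=2^{100}$ and $\ell\le2R^3$, so that $h'\ge cR^{-17/4}$. Adjacent boxes share $V_j/2$ vertices, so adjacent nonempty cores share at least $V_j/4$. The boxes with even indices tile $B_{j+1}(x)$, and $N_\emptyset\le R^{-13/4}V_{j+1}/V_j$, so $|W|\ge(1-\delta_j-R^{-13/4})V_{j+1}$. The lemma yields an $h'/2$-expander of $W-Z$ that omits at most $CR^{-1/4}V_{j+1}$ vertices of $W$. We take this to be $\K_{j+1}(x)$, choosing it by a fixed rule in coordinates relative to $x$.

For large $R_*$ we have $h'/2\ge h_{j+1}$. The new core is connected in $W-Z$ and has more than $m_{j+1}$ vertices. It cannot meet a tree with fewer than $m_{j+1}$ vertices, because every edge of $W$ leaving such a tree is in $Z$. So it lies in $U_{m_{j+1}}$, and the construction is complete.

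The construction commutes with translations. Also, $\K_j(x)$ is determined by the sizes of the trees that meet $B_j(x)$ and have fewer than $m_j$ vertices, together with their intersections with $B_j(x)$. In particular it is $\F_{m_j}$-measurable.

\begin{corollary}\label{cor:sep}
The expected number of separating edges in the slice of $x$, with one endpoint in $\K_j(x)$ and the other in $U_{m_j}$, is at most $CR_j^{-4.6}V_j$. Without the restriction to the slice, it is at most $CdR_j^{-4.6}V_j$.
\end{corollary}

\begin{proof}
If $\beta d\ge R_j^{4.6}$, use \eqref{eq:crude}. Otherwise $d\le R_j^{4.6}$. Apply Theorem \ref{thm:thin} with $m_j,h_j,V_j$ to the cores of at least $2^{-100}n/V_j$ disjoint boxes. Here
\[
\rho\le CR_j^{4.6+1.25-10.5}\sqrt{\log R_j}\le CR_j^{-4.6}.
\]
By translation invariance, $\E|\Sigma_{m_j}\cap\K_j(x)|\le CR_j^{-4.6}V_j$. Conclude using \eqref{eq:switch} and $\beta\ge1$.
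\end{proof}

\begin{lemma}\label{lem:boot}
If $R_*$ is large enough, then $\pr(\K_j(x)=\emptyset)\le R_j^{-7/2}$ for all $j\le J$.
\end{lemma}

\begin{proof}
If $B_0(x)$ contains no separating edge, it lies in one tree with at least $V_0\ge m_0$ vertices. The case $j=0$ therefore follows from \eqref{eq:crude} and the choice of $A$.

Assume the bound for $j$, and write $R=R_j$ and $m=m_{j+1}\le R^{84}$. By Corollary \ref{cor:sep} and the inductive hypothesis,
\[
\E\Delta_j(x)\le C\big(R^{-4.6}+R^{-5/4-7/2}\big)V_{j+1}\le\tfrac12R^{-9/2}V_{j+1}.
\]

To bound the variance, let $e\in F$, and let $n_e\le2m$ be the number of vertices of $B_{j+1}(x)$ that lie in a side of $e$ with fewer than $m$ vertices. Deleting $e$ can change only those cores of the array whose boxes contain one of these vertices. It can change whether an edge is separating with an endpoint outside $U_m$ only if that edge touches a side with fewer than $m$ vertices. Hence $\Delta_j(x)$ changes by at most $Cn_eV_j$.

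A given vertex $v$ is counted by at most $2m$ edges $e$. This is clear if its tree has at most $2m$ vertices. If the tree is larger, the sides not containing $v$ each hold more than half of it. They are therefore nested, and so the sides containing $v$ have distinct sizes below $m$. Thus $\sum_en_e^2\le4m^2V_{j+1}$, and Lemma \ref{lem:poincare} gives
\[
\Var\Delta_j(x)\le Cm^2V_j^2V_{j+1}\le CR^{368}V_{j+1}.
\]
Since $V_{j+1}\ge cR^{400}$, Chebyshev's inequality shows that $\K_{j+1}(x)$ is empty with probability at most $CR^{368+9-400}\le R^{-14}\le R_{j+1}^{-7/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:core}}

Constants may now depend on $d$. Let $\Gamma_j$ be the set of points $y\in(\tfrac12R_j\ZZ)^{100}\times\{0,\dots,L-1\}^{d-100}$ whose first hundred coordinates lie in $[0,\frac52R_J-R_j]$. The boxes $B_j(y)$, $y\in\Gamma_j$, cover the torus with bounded multiplicity. Put $W_j=\bigcup_{y\in\Gamma_j}\K_j(y)$. The set $\Gamma_j$ is the union of the arrays belonging to the points of $\Gamma_{j+1}$. By the construction and Lemma \ref{lem:boot},
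\begin{equation}\label{eq:nested}
W_{j+1}\subset W_j,\qquad\E|W_j\setminus W_{j+1}|\le CnR_j^{-1/4}.
\end{equation}

We glue once more. The cores indexed by $\Gamma_J$ form an array with $p=d$ and $\ell\le L$. Nonempty cores that are adjacent in one of the first hundred directions share at least $V_J/4$ vertices. Those adjacent in another direction are joined by a matching of at least $0.8V_J$ edges. This time let $Z$ consist of \emph{all} separating edges of $W_J$. Corollary \ref{cor:sep} and Lemma \ref{lem:boot} give $\E\Delta\le CnR_J^{-4.6}$, so $\Delta\le nR_J^{-3}$ except with probability $CR_J^{-1}$.

On this event $|W_J|\ge cn$, and Lemma \ref{lem:glue} gives a $cL^{-9/4}$-expander $\K^*$ that omits at most $CnR_J^{-3/4}$ vertices of $W_J$. It is connected by edges that are not separating, so it lies in one tree. Off this event put $\K^*=\emptyset$. This proves (I).

Summing \eqref{eq:nested} gives $\E|W_j\setminus\K^*|\le CnR_j^{-1/4}$. If $B_j(y)$ misses $\K^*$, then $\K_j(y)$ is either empty or a subset of $W_j\setminus\K^*$ with at least $V_j/2$ vertices. The expected number of such $y\in\Gamma_j$ is thus at most $CnR_j^{-1/4}/V_j$, which proves (II).

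Finally, let $Z_y$ be the set of separating edges inside $\K_j(y)$. If $|Z_y|<h_j|\K_j(y)|/10$, delete these edges and apply Lemma \ref{lem:prune}. This gives an $h_j/2$-expander $\K'_j(y)$ that lies in one tree and has at least $V_j/2$ vertices. Otherwise put $\K_j'(y)=\emptyset$. In both cases $|\K_j(y)\setminus\K'_j(y)|\le10|Z_y|/h_j$, which has mean at most $CR_j^{-3}V_j$ by Corollary \ref{cor:sep}. Let $E_j$ be the union of those $\K'_j(y)$, $y\in\Gamma_j$, that meet $\K^*$. Since $\K^*\subset W_j$, (III) follows. \qed

\section{Proof of Theorem \ref{thm:thin}}\label{sec:thin}

We may assume that $\rho<1$. Condition on $\F_m$ and fix a root in each component of $U_m$. Every component has at least $m$ vertices. Let $T$ be the union of independent USTs of the components, and let $\Sigma^+(T)$ be the set of vertices with at least $m$ descendants in $T$, each vertex counting as its own descendant. Write $\K=\bigcup_i\K_i$.

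We first prove a large deviation bound for $T$. It is strong enough to pay for cutting $T$ into as many as $n/m$ pieces.

\begin{lemma}\label{lem:LD}
Put $\lambda=\rho h^2/1600d$. If $C_0\ge1600$, then for an absolute constant $C$,
\[
\pr\big(|\Sigma^+(T)\cap\K|\ge4\rho n\big)\le\exp\Big(Cd\,\frac nm\log m-\frac{\lambda\rho n}2\Big).
\]
\end{lemma}

\begin{proof}
Note that $1/m\le\lambda\le1$.

\emph{Encoding.} Let $\mathcal A\subset\Sigma^+(T)$ consist of the roots, the vertices of $\Sigma^+(T)$ with no child in $\Sigma^+(T)$, and the vertices of $\Sigma^+(T)$ whose depth lies in its least populated residue class modulo $m$. Each of these three groups has at most $n/m$ elements. Every $a\in\mathcal A$ other than a root has a nearest strict ancestor $\pi(a)\in\mathcal A$, at distance at most $m$. The number of possible pairs $(\mathcal A,\pi)$ is at most
\[
\sum_{k\le3n/m}\binom nk(2m+1)^{dk}\le\exp\Big(Cd\,\frac nm\log m\Big).
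\]
Fix such a pair, and order $\mathcal A$ so that $\pi(a)$ precedes $a$. Sample $T$ by Wilson's algorithm, beginning with these vertices. If $(\mathcal A,\pi)$ is the pair belonging to $T$, then each of the resulting branches is \emph{short}, meaning that it adds at most $m$ vertices. Moreover, these branches and the roots together make up $\Sigma^+(T)$.

\emph{Crowded expanders.} Call a nonempty $\K_i$ \emph{crowded} if the forest $\Phi$ built so far contains at least $\rho|\K_i|$ of its vertices. Let $k_a$ be the number of vertices that the branch from $a$ adds to expanders that are crowded when the branch starts. Short branches add at most $\rho|\K_i|+m$ vertices to $\K_i$ before it becomes crowded. There are at most $2n/V\le\rho n/m$ nonempty sets $\K_i$, and at most $n/m\le\rho n$ roots. So when all the branches are short,
\begin{equation}\label{eq:count}
|\Sigma^+(T)\cap\K|\le3\rho n+\sum_ak_a .
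\end{equation}

\emph{One branch.} Condition on the branches preceding $a$. Let $E$ be the union of the crowded expanders with $\Phi$ removed, and let $Q$ be the trace on $E$ of the walk on $U_m$ killed on $\Phi$. By \eqref{eq:trace} and \eqref{eq:cheeger}, the spectrum of $Q$ lies in $[0,1-\lambda]$.

Suppose that the branch from $a$ is short and $k_a\ge k\ge1$. Its first and last vertices $a',b'$ in $E$ are within distance $m$ of $a$. The trace, started at the first visit to $a'$, is at $b'$ after at least $k-1$ steps. The conditional probability of this is at most
\[
\sum_{a',b'}\sum_{t\ge k-1}Q^t(a',b')\le(2m+1)^{2d}\lambda^{-1}(1-\lambda)^{k-1}.
\]
Consequently, the conditional expectation of $e^{\lambda k_a/2}\mathbf 1\{\text{the branch is short}\}$ is at most $m^{Cd}$.

There are at most $3n/m$ branches. The probability that all are short and $\sum_ak_a\ge\rho n$ is therefore at most $m^{3Cdn/m}e^{-\lambda\rho n/2}$. By \eqref{eq:count}, a union bound over $(\mathcal A,\pi)$ finishes the proof.
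\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Let $\tau$ be the number of possible values of $T$. Each of them is a possible value of the restriction of $F$ to $U_m$, and has the largest possible weight because $\beta\ge1$. So every value of this restriction has conditional probability at most $1/\tau$.

Extend the restriction to a value $T(F)$ of $T$ by a fixed rule. At most $n/m$ edges are added, so each value of $T(F)$ has at most $(em)^{n/m}$ preimages. If an edge is $m$-central in $F$, then both of its endpoints have at least $m$ descendants in $T(F)$. Thus $\Sigma_m\subset\Sigma^+(T(F))$.

Since $\lambda\rho n/2=(C_0^2/3200)\,d\,(n/m)\log m$, Lemma \ref{lem:LD} shows that for a large enough absolute constant $C_0$,
\[
\pr\big(|\Sigma_m\cap\K|\ge4\rho n\mid\F_m\big)\le(em)^{n/m}\exp\Big(Cd\,\frac nm\log m-\frac{\lambda\rho n}2\Big)\le\frac1m\le\rho .
\]
As $|\Sigma_m|\le n$, the theorem follows.
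\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:walk}

We work on the event in Theorem \ref{thm:core}(I). Let $S$ be the vertex set of the tree containing $\K^*$, let $H$ be the graph that $S$ induces, and put $N=|S|\ge cn$. We first show that almost every vertex in a large tree is close to $\K^*$ within $H$.

\begin{claim}\label{cl:near}
Let $o$ be an independent uniform vertex of the torus. For every $\eps>0$ there is $k$ such that, for all large $m$,
\[
\limsup_{L\to\infty}\pr\big(o\in U_m,\text{ and $o$ is not a vertex of $H$ within $H$-distance $k$ of }\K^*\big)\le7\eps .
\]
\end{claim}

\begin{proof}
By Theorem \ref{thm:core}(II), there is $r$ such that for all large $L$ the vertex $o$ is within distance $r$ of $\K^*$ with probability at least $1-\eps$.

By Theorem \ref{thm:HH}, there is $k$ such that, with $\pr_\infty$-probability at least $1-\eps$, any two vertices of $I_\infty$ within distance $r$ of the origin are joined by a path in $I_\infty$ of length at most $k$. The sets $U_m$ decrease to $I_\infty$. So for large $m$ the same holds for $U_m$, with probability at least $1-2\eps$. By one-endedness, for large $m$ the expected number of $m$-central edges within distance $r+k$ of the origin is at most $\eps$.

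Both statements concern local functions, so they pass to the torus by Lemma \ref{lem:local}, with $3\eps$ and $2\eps$ in place of $2\eps$ and $\eps$. By \eqref{eq:switch}, the expected number of separating edges of $U_m$ within distance $r+k$ of $o$ is then at most $2\eps$. Hence, outside an event of probability $6\eps+o(1)$, if $o\in U_m$ then it is joined to $\K^*$ by a path of length at most $k$ with no separating edge. Such a path lies in $S$.
\end{proof}

Since $S\subset U_m$, the claim shows that $S$ is approximated in density by the locally defined sets $U_m$. Together with Lemma \ref{lem:local}, this has the following consequences, all in probability. First, $N/n\to\theta:=\pr_\infty(0\in I_\infty)$, which is positive. Second, all other trees have $o(n)$ vertices, so $S$ is the vertex set of $\T_L$. Third, the law of $H$ seen from a uniform vertex converges locally to the law of $(I_\infty,0)$ given $0\in I_\infty$. This is item 1 of Assumption \ref{assn}.

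By Claim \ref{cl:near}, the $(\log\log L)$-neighbourhood of $\K^*$ in $H$ has $(1-o(1))N$ vertices in probability. By Lemma \ref{lem:thick} it is an $L^{-9/4-o(1)}$-expander. Since $N\ge cL^{100}$, this gives item 2. The next claim will give item 3.

\begin{claim}\label{cl:psi}
$\lim_{s\to\infty}\limsup_{L\to\infty}\E\psi_s(H)=0$.
\end{claim}

\begin{proof}
Let $X,Y$ be independent walks on $H$ from a uniform vertex $o\in S$. Fix $\eps>0$. By Claim \ref{cl:near}, choose $k$ so that $o$ is within $H$-distance $k$ of $\K^*$ with probability at least $1-\eps$. Constants may now depend on $k$. Put $E_{J+1}=\K^*$ and $V_{J+1}=cn$, and let $E_j^+$ be the $k$-neighbourhood of $E_j$ in $H$. By Theorem \ref{thm:core}(III), for any $j_0\le J$,
\[
\pr\big(o\notin E_j^+\text{ for some }j_0\le j\le J+1\big)\le\eps+CR_{j_0}^{-3}.
\]

Put $u_j=R_j^3$ for $j\le J$, and put $u_{J+1}=R_J^5$ and $u_{J+2}=n^{1/4}$. Let $\tau_j$ be the time of the $u_j^{0.95}$th return of $Y$ to $E_j^+$. Kac's formula and Markov's inequality give
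\[
\pr(o\in E_j^+,\ \tau_j>u_j)\le u_j^{-0.05}.
\]
By Lemmas \ref{lem:thick} and \ref{lem:spread}, once $R_{j_0}$ is large, the law of $Y_{\tau_j}$ given $H$ and $o\in E_j^+$ gives mass at most $10/V_j$ to each vertex. The transition matrix is doubly stochastic, so the same is true of $Y_{\tau_j+t}$ for every $t$. Conditioning on $X$, we obtain
\[
\pr\big(o\in E_j^+,\ \tau_j\le u_j,\ Y[u_j,u_{j+1}]\cap X[0,u_{j+1}]\ne\emptyset\big)\le\frac{10(u_{j+1}+1)^2}{V_j}\le Cu_j^{-1}.
\]

Sum over $j_0\le j\le J+1$ and repeat with $X$ and $Y$ exchanged. This gives $\E\psi_s(H)\le\eps+CR_{j_0}^{-0.15}+o(1)$ for $s\ge u_{j_0}$. To finish, take $j_0$ to be the first index with $R_{j_0}\ge r$, for a large fixed $r$; then $u_{j_0}\le r^{12}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For fixed $s\le t$, the quantity $\psi_{s,t}(H)$ is a local average, so it converges in probability to a constant. We also have $\psi_{s,t}\le\psi_s\le\psi_{s,t}+\psi_t$ for large $L$. By Claim \ref{cl:psi}, $\psi_s(H)$ therefore converges in probability to a constant, and these constants tend to $0$ as $s\to\infty$.

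Consequently, every sequence of values of $L$ has a subsequence along which the graph induced by $\T_L$ satisfies Assumption \ref{assn} almost surely, always with the same local limit. Given the vertex sets of all the trees, $\T_L$ is a UST of this graph. Theorem \ref{thm:general} gives the result, with $\sigma=\sigma_0\sqrt\theta$.
\end{proof}

\section{A criterion for convergence to the CRT}\label{sec:crit}

We now prove Theorem \ref{thm:general}. As in \cite{PR,S}, we add a sun, cut the walks of Wilson's algorithm into blocks, and compare with the complete graph. To deal with traps, we measure time by visits to the expander and use only first moments of the time spent outside it. Put
\[
r=N^{1/5},\qquad s=N^{1/10}.
\]

\subsection{Cut times and the scaling constant}

Let $(X_t)_{t\in\ZZ}$ be a two-sided walk on $I$ with $X_0=o$, and let $Y$ be an independent walk from $o$. The pair $(I,X)$ is stationary under time shifts, being a local limit of stationary pairs. By items 1 and 3 of Assumption \ref{assn}, two independent walks from $o$ almost surely coincide at only finitely many pairs of times.

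\begin{claim}
Almost surely, the cut times of $X$ are unbounded in both directions.
\end{claim}

\begin{proof}
Consider the lexicographically last pair of times at which two independent walks coincide. From that pair on, the walks have no further intersection. So $I$ almost surely has a vertex from which a two-sided walk has a cut time at $0$ with positive probability.

The existence of a cut time is a shift-invariant event. Up to null sets it is therefore determined both by $(I,X_t)_{t\le0}$ and by $(I,X_t)_{t\ge0}$, which are independent given $(I,X_0)$. Hence its indicator is a function of $(I,X_0)$. By shift invariance and connectedness this function does not depend on the root, so it equals $1$. Poincar\'e recurrence completes the proof.
\end{proof}

Loop-erasing between consecutive cut times defines the retained times of $X$ and a set $\Lambda$ of retained vertices. Put
\[
\gamma=\pr(0\text{ is retained}),\qquad\alpha=\pr\big(0\text{ is retained},\ Y[1,\infty)\cap\Lambda=\emptyset\big).
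\]
The time after a cut time is retained, so $\gamma>0$. The walk $Y$ visits $\Lambda$ finitely often, so with positive probability some vertex of $\Lambda$ has a positive escape probability. By stationarity, $\alpha>0$. We will show that $\sigma_0=\gamma/\sqrt\alpha$.

\begin{claim}\label{cl:block}
With probability $1-o(1)$, a stationary two-sided walk on $H$, restricted to $[-5r,5r]$, has cut times in both $[-s,0)$ and $[0,s]$. If $\xi,\xi'$ are independent stationary walks on $H$ with $r$ steps, then
\[
\E|\LE(\xi)|\sim\gamma r,\qquad\pr\big(\xi'\cap\LE(\xi)\ne\emptyset\big)\sim\alpha r^2/N .
\]
\end{claim}

\begin{proof}
Fix $k$. By item 3, with probability close to $1$ when $t$ is large, a time in $[-k,k]$ is a cut time for the window $[-t,t]$ exactly when it is one for $[-5r,5r]$. The first assertion now follows from local convergence and the previous claim.

For the same reason, if $a\in[\eps r,(1-\eps)r]$, then with high probability the retained times of $\xi$ near $a$ are determined by a bounded window around $a$. Hence $\pr(a\text{ is retained})\to\gamma$ uniformly in such $a$, which gives the mean length.

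Finally, decompose according to the first time $b$ at which $\xi'$ visits $\LE(\xi)$, and reverse $\xi'[0,b]$. This gives
\[
\pr\big(\xi'\cap\LE(\xi)\ne\emptyset\big)=\frac1N\sum_{a,b=0}^r\pr\big(a\text{ is retained},\ Y[1,b]\cap\LE(\xi)=\emptyset\big),
\]
where $Y$ is an independent walk from $\xi_a$. By item 3, intersections of $Y$ and $\xi$ outside a large bounded window have small probability. So the summand tends to $\alpha$ uniformly for $a,b\in[\eps r,(1-\eps)r]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

Let $\K$ be the expander in item 2. Fix $k\ge2$, a small $\eps>0$ and a large $T$. As $|\K|\sim N$, we may take our $k$ sample points $x_1,\dots,x_k$ uniformly in $\K$. Join a sun to the vertices of $\K$, with weights such that the walk jumps to it with probability $\eps/\sqrt N$ at each visit to $\K$. We run Wilson's algorithm rooted at the sun, using independent infinite walks from $x_1,\dots,x_k$ and independent coins for the jumps.

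\textbf{Periods and blocks.} Cut each walk into consecutive \emph{periods}, each containing $r+s$ visits to $\K$ and starting at such a visit. The \emph{block} $\xi_u$ of a period $u$ consists of its first $r$ steps. We consider $B=T\sqrt N/r$ periods of each walk, ordered first by walk and then by time. Consecutive periods of the same walk are called \emph{neighbours}. A period is \emph{killed} if one of its coins prescribes a jump to the sun. This happens independently for each period, with probability $p\sim\eps r/\sqrt N$.

The trace on $\K$ has spectral gap at least $cN^{-1/20}$. After $s$ or more steps, its law is therefore uniform up to a factor $1+O(e^{-N^{1/30}})$. Consider the positions of each trace at times $0,\ r,\ r+s,\ 2r+s,\ 2r+2s,\dots$. We may assume that they are independent and uniform, and are joined by independent bridges; this changes the law by a density that is uniformly $1+o(1)$.

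The blocks are now independent and identically distributed. Two collections of periods are independent if they contain no common or neighbouring periods. By Kac's formula, a period has mean length $(1+o(1))r$ and spends on average at most $2r/N$ steps at any given vertex.

Up to the above density, a block is a stationary walk conditioned to start in $\K$. Two stationary blocks intersect, with one of them starting outside $\K$, with probability $o(r^2/N)$. So Claim \ref{cl:block} gives
\[
\E|\LE(\xi_u)|\sim\gamma r,\qquad\kappa:=\pr\big(\xi_u\cap\LE(\xi_v)\ne\emptyset\big)\sim\alpha r^2/N\quad(u\ne v).
\]

Call a period \emph{regular} if the path formed by it and its neighbours has a cut time $t^-$ within the first $s$ steps of its block and a cut time $t^+$ within the last $s$ steps. The times in $(t^-,t^+]$ then form its \emph{middle}. All other times, including all times of irregular periods, are \emph{junk}. By Claim \ref{cl:block} and reversibility, a period is regular with probability $1-o(1)$. So it contains on average $o(r)$ junk times.

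With probability $1-o(1)$, the following hold:
\begin{enumerate}[(a)]
\item the total number of junk times is $o(\sqrt N)$;
\item if two distinct periods that are not neighbours visit the same vertex, then both visits are at middle times;
\item each block meets at most one other block, neighbouring blocks are disjoint, and the blocks of killed periods and of the first period of each walk meet no other block. The first periods are not killed.
\end{enumerate}
Indeed, (a) is Markov's inequality. For (b), periods two apart in the same walk meet with total probability $O(Br^2/N)=o(1)$. In all other cases, the junk of one period is independent of the other period, so the expected number of offending pairs of times is $O(B^2)\cdot o(r)\cdot r/N=o(1)$. For (c), a block meets any given path of $r$ steps with probability $O(r^2/N)$. The failure probability is thus $O(B^3r^4/N^2+B^2pr^2/N+Br^2/N+p)=o(1)$.

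\textbf{The index process.} Draw an arrow $u\to v$ if $v$ precedes $u$ and $\xi_u$ meets $\LE(\xi_v)$. Arrows with disjoint indices are independent, and two given arrows sharing an index are both present with probability $O(r^4/N^2)$. By the Chen--Stein bound \cite{AGG}, the array of arrows is within total variation distance $O(B^3r^4/N^2)=o(1)$ of an array of independent Bernoulli$(\kappa)$ variables. In particular the number of arrows is tight.

For each walk in turn, build a list by going through its periods $u$ as follows:
\begin{enumerate}[(1)]
\item if $u$ is killed, attach the list to the sun and stop;
\item if $u\to v$ with $v$ on an earlier list, attach the list to $v$ and stop;
\item if $u\to v$ with $v$ on the current list, delete the entries after $v$;
\item otherwise append $u$.
\end{enumerate}
All $k$ lists stop within $B$ periods, except with probability $ke^{-\eps T}+o(1)$.

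Let $M=1/\kappa$. Give each index an independent uniform vertex of $K_M$, and draw an arrow whenever two of these vertices coincide. The Chen--Stein bound applies to this array too, so it can be coupled to agree with ours with probability $1-o(1)$. When the arrows are disjoint, rules (1)--(4) are exactly Wilson's algorithm on $K_M$ with a sun that is reached with probability $p$ at each step. Let $d_M(i,j)$ be the distance between the starting points of lists $i$ and $j$ in the resulting forest, with the sun removed.

\textbf{The algorithm on $H$ follows the index process.} Assume (a)--(c). Let $\Lambda_v$ be the loop-erasure of the middle of $v$, or the empty set if $v$ is irregular. If $v$ is regular, this is the part of $\LE(\xi_v)$ contributed by middle times. By (b), $u\to v$ if and only if the middle of $u$ meets $\Lambda_v$. Call a period \emph{spent} once rule (1), (2) or (3) has been applied with it in the role of $u$ or $v$.

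We claim, by induction on periods, that the forest built on $H$ has the following form. Apart from pieces of spent periods, it has one piece for each listed period $v$, made of $\Lambda_v$ and junk. The pieces are joined as the lists prescribe.

For the inductive step, consider first a loop closed within one period or between neighbours. It cannot straddle a cut time $t^\pm$, so it either lies within one middle or consists of junk. Such loops therefore reduce the middle of $u$ to $\Lambda_u$ and leave all earlier pieces $\Lambda_v$ intact.

By (b) and (c), the only other way for $u$ to hit the forest is for its middle to hit the middle of its unique partner $v$. This partner is not yet spent. So what remains of its middle is $\Lambda_v$ if $v$ is listed, and nothing otherwise. A hit thus occurs exactly when rule (2) or (3) applies. Under rule (2) the walk stops on $\Lambda_v$. Under rule (3) everything after some vertex of $\Lambda_v$ is erased, and the rest of period $u$ affects only the pieces of $u$ and $v$. This completes the induction.

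The number of spent periods is tight, and the path between two starting points in the index forest is a union of a tight number of intervals of indices. By Kolmogorov's inequality, the sums of $|\LE(\xi_v)|$ over intervals differ from their means by $O(r\sqrt B)=o(\sqrt N)$ in probability, uniformly over intervals. Using (a), we conclude that if all the lists are connected without the sun, then so are $x_1,\dots,x_k$, and their distances in the forest are
\begin{equation}\label{eq:dist}
\gamma r\,d_M(i,j)+o(\sqrt N)=\frac\gamma{\sqrt\alpha}\sqrt N\cdot\frac{d_M(i,j)}{\sqrt M}+o(\sqrt N)
\end{equation}
in probability.

\textbf{Removing the sun.} On $K_M$, given that the first branch has reached $j$ vertices, its next step is to the sun with probability $p+(1-p)j/M$. Since $p\sqrt M\to\eps/\sqrt\alpha$, this branch has at least $\sqrt{\eps M}$ vertices with probability $1-O(\eps)$. Each later walk then hits it before the sun with probability $1-O(\sqrt\eps)$. So the lists are connected without the sun with probability $1-O(\sqrt\eps)$.

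On that event, stochastic domination lets us identify the distances in the two forests with the corresponding distances in USTs of $H$ and $K_M$. By Aldous' theorem \cite{A1,A3}, the distances in the UST of $K_M$, divided by $\sqrt M$, converge to those between $k$ samples from the CRT. Letting $N\to\infty$, then $T\to\infty$, and then $\eps\to0$ in \eqref{eq:dist} proves the theorem with $\sigma_0=\gamma/\sqrt\alpha$. \qed

\section{Comments and open questions}\label{sec:end}

Claim \ref{cl:near} leaves out $o(n)$ vertices of the giant. They are invisible in the Gromov--Prohorov topology, but we have not excluded that they form long thin branches, shielded from the core by other trees. Ruling this out amounts to proving the lower mass bound of \cite{ANS} for the arboreal gas.

\begin{open}
Does the convergence in Theorem \ref{thm:main} hold in the GHP topology? In particular, does the diameter of $\T_L$, divided by $\sigma\sqrt n$, converge to the diameter of the CRT?
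\end{open}

The restriction on the dimension comes mainly from the variance bound in Lemma \ref{lem:boot}. That bound allows a single edge to alter every core that its sides touch, so a box must be much larger than the trees being removed. We have not optimised the exponents, but this argument does not appear able to reach dimension five. The assumption $\beta d\ge A$ is used only to start the induction.

\begin{open}
Does Theorem \ref{thm:main} hold for every $d\ge5$ and every $\beta$ with $\pr_\infty(0\in I_\infty)>0$?
\end{open}

\end{document}
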